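\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{question}[theorem]{\bf Question}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cone}{cone}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Nt}{\widetilde{N}}

\title[Manifolds whose loops cannot all be shortened]{Negatively curved manifolds whose loops cannot all be shortened}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete $n$-manifold of sectional curvature at most $-1$ whose balls have volume $o(e^{(n-1)R})$, or whose injectivity radius is bounded above, or, more generally, which is conservative at infinity. We prove that every $\pi_1$-injective $1$-Lipschitz map from $M$ to a complete $n$-manifold of Ricci curvature at least $-(n-1)$ is a Riemannian covering, and that both manifolds are then hyperbolic. (This fails for volume growth $O(e^{(n-1)R})$.) It is enough that the loops at one point are not lengthened and, when the target is hyperbolic, that the free homotopy classes are not lengthened. Neither the volume nor the topology is assumed to be finite.
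\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be connected complete Riemannian manifolds without boundary, of the same dimension $n\geq2$. We assume throughout that
$$
\sec_M\leq-1\qquad\text{and}\qquad \Ric_N\geq-(n-1).
$$
No other curvature bound is imposed. The volumes may be infinite, and the fundamental groups need not be finitely generated. The word {\it hyperbolic} means of constant curvature $-1$.

Fix $x\in M$ and set $\Gamma=\pi_1(M,x)$. For $\gamma\in\Gamma$, let $|\gamma|$ be the length of the shortest loop at $x$ representing $\gamma$, and let $\ell_M(\gamma)$ be the infimum of the lengths in its free homotopy class. We use the same notation in $N$. We ask whether an injective homomorphism $\rho:\Gamma\to\pi_1(N,y)$ can decrease some of these lengths while increasing none.

For hyperbolic surfaces of finite type, the answer depends on the boundary. Thurston proved that between two distinct hyperbolic structures of finite area some closed geodesic gets longer \cite[Theorem 3.1]{Thurston}. If the surface has geodesic boundary (equivalently, if its complete extension has a funnel), all the simple closed geodesics can be shortened. This was shown by Parlier \cite{Parlier} and, with a uniform factor, by Papadopoulos and Th\'eret \cite{PT}, who used Thurston's method of removing strips.

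If $M$ and $N$ are closed and $|\rho(\gamma)|\leq|\gamma|$ for all $\gamma$, then counting orbit points gives $n-1\leq h(M)\leq h(N)\leq n-1$ for the volume entropies. The rigidity theorems of Hamenst\"adt \cite{Hamenstadt} (see also Bourdon \cite{Bourdon}) and of Ledrappier and Wang \cite{LW} then imply that both manifolds are hyperbolic. This argument breaks down in infinite volume. For example, if $M$ is a regular covering of a closed hyperbolic manifold with non-amenable deck group, the orbits of $\Gamma$ grow with an exponent smaller than $n-1$, by a theorem of Brooks \cite{Brooks}. Counting then leaves room for shortening all the lengths by a definite factor.

We shall see that rigidity requires only the absence of boundary, in a measure-theoretic sense. Let $o$ be a lift of $x$ to the universal covering $\Mt$. Let $S$ be the unit sphere of $T_o\Mt$, with its round probability measure $\sigma$. We identify $S$ with the boundary at infinity of $\Mt$, so that $\Gamma$ acts on it by homeomorphisms. For a Borel set $A\subset S$, let $\cone(A)$ be the union of the geodesic rays from $o$ with direction in $A$. We call $A$ {\it free} if, for every $c$, only finitely many $\gamma\in\Gamma$ satisfy
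$$
d\bigl(\cone(A),\gamma\cone(A)\bigr)\leq c .
$$
A compact set of directions leading into a funnel is an example. We say that $M$ is {\it conservative} (at $x$) if every free set has measure zero. By Lemma \ref{le:criteria}, each of the following conditions is sufficient.
\begin{enumerate}
\item[(i)] $\liminf_{R\to\infty}e^{-(n-1)R}\vol B(x,R)=0$.
\item[(ii)] The injectivity radius of $M$ is bounded above. This holds for every regular covering of a closed manifold other than the universal one.
\item[(iii)] No Borel subset of $S$ of positive measure has pairwise disjoint $\Gamma$-translates.
\end{enumerate}
For hyperbolic $M$, condition (iii) is the hypothesis of Sullivan's quasiconformal rigidity theorem, and Sullivan proved that it is equivalent to (i) \cite{Sullivan}.

Our main result, Theorem \ref{th:loops}, is the following. {\it If $M$ is conservative and $|\rho(\gamma)|\leq|\gamma|$ for all $\gamma$, then $M$ and $N$ are hyperbolic and $\rho$ is induced by a Riemannian covering.} In particular, every $\pi_1$-injective $1$-Lipschitz map $M\to N$ is a Riemannian covering. The method also gives a stability statement for closed manifolds which requires no bound on the diameter or on the volume (Corollary \ref{co:stable}).

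In variable curvature, an inequality between lengths of closed geodesics does not directly give an inequality between based loops. Nevertheless, Theorem \ref{th:geodesics} says that {\it if $M$ is conservative, $N$ is hyperbolic and $\ell_N(\rho(\gamma))\leq\ell_M(\gamma)$ for all $\gamma$, then $M$ is hyperbolic and $\rho$ is induced by a Riemannian covering.} The base point of $N$ is found by means of an isodiametric inequality on the light cone.

The proofs use a measure on $S$ constructed from the geometry of $N$. As in the work of Culler and Shalen \cite{CS}, an element that carries the complement of a small set into a small set must have large displacement. Thus each $\gamma$ determines two round caps in $S$, at least one of which has no less than its round measure. A density argument, in the spirit of \cite{Sullivan}, then shows that our measure is $\sigma$.

\section{Shortening all the based loops}

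Let $U:\R\to(0,1)$ be the increasing bijection whose derivative is proportional to $\cosh^{1-n}$. We have $U(s)+U(-s)=1$. For $\alpha\in S$ and $s\in\R$, consider the round cap
$$
C(\alpha,s)=\{\theta\in S:\theta\cdot\alpha\geq\tanh s\}.
$$
Its Euclidean radius is $2/\sqrt{1+e^{2s}}$. Since $t=\theta\cdot\alpha$ has density proportional to $(1-t^2)^{(n-3)/2}$, its measure is $U(-s)$.

We first work in the universal covering $\Nt$. The next lemma is a gradient comparison in the manner of Kr\"oger \cite{Kroger} and Bakry and Qian \cite{BQ}. We prove it because we need the equality case.

\begin{lemma}[Gradient comparison]\label{le:gradient}
Let $u:\Nt\to(0,1)$ be harmonic and let $w=U^{-1}\circ u$. Then $|\nabla w|\leq1$. If equality holds at some point, then $\varphi=\sinh w$ satisfies
\begin{equation}\label{eq:hess}
\Hess\varphi=\varphi\, g_{\Nt}.
\end{equation}
\end{lemma}

\begin{proof}
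Set $P=|\nabla w|^2$. By Yau's estimate \cite{Yau1}, positive harmonic functions on $\Nt$ have bounded logarithmic gradient. Applying this to $u$ and $1-u$, we get $|\nabla u|\leq c\min(u,1-u)\leq c'U'(w)$. Hence $P$ is bounded.

The equation $\Delta u=0$ reads $\Delta w=(n-1)P\tanh w$. At a point where $P>0$, the value of $\Hess w$ in the unit direction of $\nabla w$ is $w_{11}=\langle\nabla w,\nabla P\rangle/(2P)$, and
$$
|\Hess w|^2\geq\frac{(\Delta w-w_{11})^2}{n-1}\geq(n-1)P^2\tanh^2w-\tanh w\,\langle\nabla w,\nabla P\rangle .
$$
Moreover,
$$
\langle\nabla w,\nabla\Delta w\rangle=(n-1)P^2\cosh^{-2}w+(n-1)\tanh w\,\langle\nabla w,\nabla P\rangle .
$$
Bochner's formula therefore gives
\begin{equation}\label{eq:bochner}
\tfrac12\Delta P\geq(n-1)P(P-1)+(n-2)\tanh w\,\langle\nabla w,\nabla P\rangle ,
\end{equation}
and this inequality is trivially true where $P=0$. By the Omori--Yau maximum principle \cite{Yau1}, there is a sequence of points along which $P\to\sup P$, $|\nabla P|\to0$ and $\limsup\Delta P\leq0$. Hence $\sup P\leq1$.

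Suppose that $P=1$ somewhere. By (\ref{eq:bochner}), the strong maximum principle applies to $1-P$, so $P\equiv1$. Then $\Hess w(\nabla w,\cdot)=0$, and Bochner's formula gives
$$
|\Hess w|^2\leq(n-1)\tanh^2w=(\Delta w)^2/(n-1).
$$
This is the equality case of the Cauchy--Schwarz inequality on $(\nabla w)^\perp$. Thus $\Hess w=\tanh w\,(g_{\Nt}-dw^2)$, which gives (\ref{eq:hess}).
\end{proof}

From now on, $\rho:\Gamma\to\pi_1(N,y)$ is an injective homomorphism. Through $\rho$, the group $\Gamma$ acts on $\Nt$ freely and properly discontinuously. The following is a version of Garnett's construction of harmonic measures \cite{Garnett}.

\begin{lemma}\label{le:family}
There is a family $(m_q)_{q\in\Nt}$ of Borel probability measures on $S$ such that $m_{\rho(\gamma)q}=\gamma_*m_q$ and such that $q\mapsto m_q(A)$ is harmonic for every Borel set $A$.
\end{lemma}

\begin{proof}
Choose a continuous function $\chi\geq0$ on $\Nt$ whose $\rho(\Gamma)$-translates form a locally finite partition of unity. The family $p_q=\sum_\gamma\chi(\rho(\gamma)^{-1}q)\,\gamma_*\sigma$ is equivariant. The heat kernel $H_t$ of $\Nt$ has total mass $1$, because the Ricci curvature is bounded below \cite{Yau2}. Hence
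$$
m^T_q=\frac1T\int_1^{T+1}\!\!\int_{\Nt}H_t(q,q')\,p_{q'}\,dq'\,dt
$$
is an equivariant family of probability measures.

For $\psi\in C(S)$, the function $q\mapsto\int\psi\,dm^T_q$ is bounded by $\|\psi\|_\infty$, and its Laplacian is bounded by $2\|\psi\|_\infty/T$. By interior elliptic estimates and the separability of $C(S)$, there is a sequence $T\to\infty$ along which all these functions converge locally uniformly. The limits are harmonic, and they define the measures $m_q$. Harmonicity passes to Borel sets, since bounded pointwise limits of harmonic functions are harmonic.
\end{proof}

We fix such a family. The next lemma plays the role of the displacement estimate of \cite{CS}.

\begin{lemma}\label{le:two}
Let $\gamma\in\Gamma$, and let $A,A'$ be Borel sets with $A\cup\gamma A'=S$. Suppose that
\begin{equation}\label{eq:small}
m_q(A)\leq U(-s)\quad\text{and}\quad m_q(A')\leq U(-s'),
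\end{equation}
where $s+s'>0$. Then $d(q,\rho(\gamma)q)\geq s+s'$. If equality holds, then both inequalities in (\ref{eq:small}) are equalities, and the function $q'\mapsto\sinh U^{-1}(m_{q'}(A))$ satisfies (\ref{eq:hess}).
\end{lemma}

\begin{proof}
Set $u(q')=m_{q'}(A)$. Then $u(q)\leq U(-s)$, whereas
$$
u(\rho(\gamma)q)=m_q(\gamma^{-1}A)\geq1-m_q(A')\geq U(s').
$$
Thus $u$ is not constant, and by the maximum principle it takes its values in $(0,1)$. The $1$-Lipschitz function $w=U^{-1}\circ u$ increases by at least $s+s'$ from $q$ to $\rho(\gamma)q$. If the distance equals $s+s'$, no inequality above is strict, and $|\nabla w|=1$ along a minimizing geodesic between these points. We conclude by Lemma \ref{le:gradient}.
\end{proof}

We now turn to $\Mt$. Let $g_0=dr^2+\sinh^2r\,d\theta^2$ be the hyperbolic metric, written in the polar coordinates of $\Mt$ at $o$. By Rauch's theorem, $g_{\Mt}\geq g_0$.

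Let $a=\exp_o(l\alpha)$, with $l>0$ and $\alpha\in S$, and let $\theta\in S$. By Hessian comparison, the function $F(r)=\cosh d(a,\exp_o(r\theta))$ satisfies $E:=F''-F\geq0$. Solving this equation, we get
\begin{equation}\label{eq:cosine}
F(r)=\cosh r\cosh l-(\theta\cdot\alpha)\sinh r\sinh l+\int_0^r\sinh(r-t)E(t)\,dt .
\end{equation}
Let $b_\theta$ be the Busemann function of $\theta$ that vanishes at $o$. Multiplying by $2e^{-r}$ and letting $r\to\infty$, we get
\begin{equation}\label{eq:busemann}
e^{b_\theta(a)}=\cosh l-(\theta\cdot\alpha)\sinh l+\int_0^\infty e^{-t}E(t)\,dt .
\end{equation}

Let $z=\exp_o(r\theta)$, and let $(z|a)=\frac12(r+l-d(z,a))$ be the Gromov product. By (\ref{eq:cosine}), $\cosh d(z,a)\geq\frac12|\theta-\alpha|^2\sinh r\sinh l$. Since $r,l\geq(z|a)$, it follows that
\begin{equation}\label{eq:angle}
|\theta-\alpha|\leq4e^{-(z|a)}\quad\text{whenever }(z|a)\geq1 .
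\end{equation}
We shall also use three standard facts about curvature at most $-1$. The distance from $a$ to the segment $[o,z]$ is at most $l-(z|a)$ plus a universal constant. Asymptotic rays come arbitrarily close to each other. A nontrivial element of $\Gamma$ fixes at most two points of $S$.

For $\gamma\neq1$, write $\gamma o=\exp_o(|\gamma|\alpha_\gamma)$. For real numbers $s,s'$ with $s+s'=|\gamma|$, consider the closed set
$$
A(\gamma,s)=\{\theta\in S: e^{b_\theta(\gamma o)}\leq\cosh s'/\cosh s\}.
$$
We have $\cosh s'/\cosh s=\cosh|\gamma|-\tanh s\,\sinh|\gamma|$ and $b_{\gamma^{-1}\theta}(\gamma^{-1}o)=-b_\theta(\gamma o)$. Together with (\ref{eq:busemann}), these identities give
\begin{equation}\label{eq:cover}
A(\gamma,s)\subset C(\alpha_\gamma,s)\qquad\text{and}\qquad A(\gamma,s)\cup\gamma A(\gamma^{-1},s')=S .
\end{equation}

\begin{lemma}\label{le:criteria}
Each of the conditions {\rm(i)}, {\rm(ii)}, {\rm(iii)} of the introduction implies that $M$ is conservative.
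\end{lemma}

\begin{proof}
Let $A$ be a free set of positive measure. We show that the three conditions fail.

The projection from $\cone(A)$ to $M$ is at most $k$-to-one for some $k$. Since $g_{\Mt}\geq g_0$, the volume of $B(x,R)$ is at least $\sigma(A)/k$ times that of a ball of radius $R$ in $\HH^n$. Thus (i) fails.

Suppose that (ii) holds, and let $\theta\in A$. Every point of the ray with direction $\theta$ is moved a bounded distance by some nontrivial element. Since $A$ is free, only finitely many elements occur, and one of them must fix $\theta$. Hence $A$ is countable, which is absurd.

Finally, if $A$ meets $\gamma A$, the distance between $\cone(A)$ and $\gamma\cone(A)$ is zero. This happens for only finitely many $\gamma\neq1$. The complement of their fixed points is covered by countably many open sets, each disjoint from its images under these elements. One of these open sets meets $A$ in a set of positive measure, and this intersection has pairwise disjoint translates. Thus (iii) fails.
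\end{proof}

By a {\it divergent sequence} we mean a sequence $(\gamma_k,s_k,s'_k)$ with $\gamma_k\in\Gamma$, $s_k+s'_k=|\gamma_k|$ and $s_k,s'_k\to\infty$. We associate with it the caps
$$
C_k=C(\alpha_{\gamma_k},s_k)\qquad\text{and}\qquad C'_k=C(\alpha_{\gamma_k^{-1}},s'_k).
$$

\begin{lemma}[Recurrence]\label{le:recurrence}
Suppose that $M$ is conservative, and let $A\subset S$ be a Borel set of positive measure. Then there are a divergent sequence, a constant $c$ and points $\theta_k,\theta'_k\in A$ such that
$$
|\theta_k-\alpha_{\gamma_k}|\leq ce^{-s_k}\qquad\text{and}\qquad|\theta'_k-\alpha_{\gamma_k^{-1}}|\leq ce^{-s'_k}.
$$
In particular, the orbit $\Gamma o$ accumulates at every point of $S$.
\end{lemma}

\begin{proof}
We look for distinct elements $\gamma_k$ and points $z_k,z'_k\in\cone(A)$ such that $d(z_k,\gamma_kz'_k)$ is bounded and such that
$$
s_k:=(z_k|\gamma_ko)\qquad\text{and}\qquad s'_k:=|\gamma_k|-s_k
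$$
both tend to infinity. Note that $s'_k=(\gamma_k^{-1}z_k|\gamma_k^{-1}o)=(z'_k|\gamma_k^{-1}o)+O(1)$. By (\ref{eq:angle}), the directions of $z_k$ and $z'_k$ will then have the required property for large $k$.

First suppose that there is a direction $\theta\in A$, fixed by no nontrivial element, whose ray contains points $z_k\to\theta$ projecting to a compact subset of $M$. The group $\Gamma$ is nontrivial, since $S$ is not free. Hence there are elements $\gamma_k\neq1$ with $d(z_k,\gamma_kz_k)$ bounded. An element occurring infinitely often would fix $\theta$, so we may assume that they are distinct. Take $z'_k=z_k$. Since $d(z_k,\gamma_ko)=d(z_k,o)+O(1)$, both $s_k$ and $s'_k$ are equal to $|\gamma_k|/2+O(1)$.

Otherwise, $d(x,\exp_x(r\theta))\to\infty$ as $r\to\infty$, for almost every $\theta\in A$. By Egorov's theorem, we may replace $A$ by a subset of positive measure on which the convergence is uniform. This set is not free, so there are distinct $\gamma_k$ and points $z_k,z'_k\in\cone(A)$ with $d(z_k,\gamma_kz'_k)$ bounded. If $s'_k$ had a bounded subsequence, $\gamma_ko$ would stay at bounded distance from a point of $[o,z_k]$. These points would go to infinity in $\cone(A)$ while their projections stay at bounded distance from $x$, contradicting uniformity. The same argument, applied to $\gamma_k^{-1}o$ and $[o,z'_k]$, shows that $s_k\to\infty$.

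The last assertion follows by taking for $A$ an arbitrarily small cap.
\end{proof}

\begin{proposition}\label{pr:density}
Suppose that $M$ is conservative. Let $m$ be a finite Borel measure on $S$ such that every divergent sequence satisfies
\begin{equation}\label{eq:pair}
\limsup_{k\to\infty}\ \max\left(\frac{m(C_k)}{\sigma(C_k)},\frac{m(C'_k)}{\sigma(C'_k)}\right)\geq1 .
\end{equation}
Then $m\geq\sigma$.
\end{proposition}

\begin{proof}
Let $h$ be the density of the absolutely continuous part of $m$. Suppose that $h\leq1-\epsilon$ on a set of positive measure, for some $\epsilon>0$. By the Lebesgue differentiation theorem, almost every $\theta$ satisfies
$$
\lim_{r\to0}\frac{|m-h(\theta)\sigma|\,(B(\theta,r))}{\sigma(B(\theta,r))}=0,
$$
where $B(\theta,r)$ is the Euclidean ball in $S$. By Egorov's theorem, applied along dyadic radii, the convergence is uniform on a set $A$ of positive measure on which $h\leq1-\epsilon$.

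Apply Lemma \ref{le:recurrence} to $A$. The cap $C_k$ is contained in $B(\theta_k,(c+2)e^{-s_k})$, and the proportion of this ball that it fills is bounded below. Hence $m(C_k)\leq(1-\epsilon+o(1))\,\sigma(C_k)$. The same holds for $C'_k$, which contradicts (\ref{eq:pair}). Thus $h\geq1$ almost everywhere.
\end{proof}

\begin{theorem}\label{th:loops}
Let $M$ and $N$ be complete $n$-manifolds with $\sec_M\leq-1$ and $\Ric_N\geq-(n-1)$, and suppose that $M$ is conservative at $x$. Let $\rho:\pi_1(M,x)\to\pi_1(N,y)$ be an injective homomorphism with $|\rho(\gamma)|\leq|\gamma|$ for all $\gamma$. Then $M$ and $N$ are hyperbolic, and $\rho$ is induced by a Riemannian covering $(M,x)\to(N,y)$.
\end{theorem}

\begin{proof}
Let $q\in\Nt$ be the base lift of $y$, so that $d(q,\rho(\gamma)q)\leq|\gamma|$. Let $\gamma\neq1$ and $s+s'=|\gamma|$. By (\ref{eq:cover}) and Lemma \ref{le:two}, we cannot have both
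$$
m_q(C(\alpha_\gamma,s))<U(-s)\qquad\text{and}\qquad m_q(C(\alpha_{\gamma^{-1}},s'))<U(-s').
$$
Hence $m_q$ satisfies (\ref{eq:pair}). Since it is a probability measure, Proposition \ref{pr:density} gives
$$
m_q=\sigma .
$$

It follows that $A(\gamma,s)$ and $A(\gamma^{-1},s')$ satisfy (\ref{eq:small}), and we are in the equality case of Lemma \ref{le:two}. For all $\gamma\neq1$ and $s\in\R$, we obtain the following.
\begin{enumerate}
\item[(a)] $d(q,\rho(\gamma)q)=|\gamma|$.
\item[(b)] $A(\gamma,s)=C(\alpha_\gamma,s)$, because a closed subset of full measure in a cap is the whole cap.
\item[(c)] The function $\varphi_{\gamma,s}(q')=\sinh U^{-1}\bigl(m_{q'}(C(\alpha_\gamma,s))\bigr)$ satisfies (\ref{eq:hess}).
\end{enumerate}

Let us show that $M$ is hyperbolic. Given $\theta\neq\pm\alpha_\gamma$, apply (b) with $\tanh s=\theta\cdot\alpha_\gamma$. We find that the integral in (\ref{eq:busemann}) vanishes for $a=\gamma o$, so $E\equiv0$. By (\ref{eq:cosine}) and continuity, the distance to $\gamma o$ is the same function for $g_{\Mt}$ and for $g_0$.

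At a point $z\notin\Gamma o$, the differential of this function has norm $1$ for both metrics. The orbit accumulates at every point of the sphere at infinity of $g_0$, by Lemma \ref{le:recurrence}. Hence, as $\gamma$ varies, these differentials are dense in the $g_0$-unit sphere of $T^*_z\Mt$. The two metrics therefore agree at $z$, and by continuity everywhere.

Let us show that $N$ is hyperbolic. We now identify $\Mt$ with the hyperboloid $\HH^n$ in $\R^{n,1}$, where $\langle v,v\rangle=-v_0^2+v_1^2+\dots+v_n^2$ and $o=(1,0)$. The cap $C(\alpha_\gamma,s)$ is the set of $\theta$ such that $\langle(1,\theta),v_{\gamma,s}\rangle\geq0$, where $v_{\gamma,s}=(\sinh s,\cosh s\,\alpha_\gamma)$. Let $\nu_z$ be the visual probability measure of $z\in\HH^n$. Then
\begin{equation}\label{eq:visual}
\sinh U^{-1}\bigl(\nu_z(C(\alpha_\gamma,s))\bigr)=\langle z,v_{\gamma,s}\rangle .
\end{equation}
Indeed, this holds for every cap when $z=o$, and the general case follows by applying an isometry. For $\beta\in\Gamma$ we have $m_{\rho(\beta)q}=\beta_*\sigma=\nu_{\beta o}$, and therefore
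$$
\varphi_{\gamma,s}(\rho(\beta)q)=\langle\beta o,v_{\gamma,s}\rangle .
$$
By Lemma \ref{le:recurrence}, the vectors $\beta o$ span $\R^{n,1}$, and so do the vectors $v_{\gamma,s}$. Hence the space of solutions of (\ref{eq:hess}) has dimension at least $n+1$.

A solution satisfies $\varphi''=\varphi$ along unit speed geodesics, so it is determined by its value and its gradient at any one point. Consequently, every tangent vector of $\Nt$ is the gradient of a solution. Differentiating the equation $\nabla_X\nabla\varphi=\varphi X$, we get
$$
R(X,Y)\nabla\varphi=d\varphi(X)\,Y-d\varphi(Y)\,X .
$$
Thus $\Nt$ has constant curvature $-1$.

By (a), the map $\gamma o\mapsto\rho(\gamma)q$ preserves distances, hence Lorentz products. As $\Gamma o$ spans $\R^{n,1}$, this map extends to a unique isometry $\Phi:\Mt\to\Nt$. By uniqueness, $\Phi$ is $\rho$-equivariant, and it descends to the required covering.
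\end{proof}

\begin{corollary}\label{co:lipschitz}
If $M$ is conservative, every $\pi_1$-injective $1$-Lipschitz map $f:M\to N$ is a Riemannian covering between hyperbolic manifolds. In particular, a complete metric $g\leq g_M$ on $M$ with $\Ric_g\geq-(n-1)$ is equal to $g_M$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:loops} to $\rho=f_*$, and let $\tilde f$ be the lift of $f$ that sends $o$ to $q$. The map $\Phi^{-1}\circ\tilde f$ is a $1$-Lipschitz self-map of $\HH^n$, so its fixed set is closed and convex. This set contains $\Gamma o$, which accumulates at every point at infinity. Hence $\tilde f=\Phi$.
\end{proof}

Manifolds of infinite volume arise as limits of closed manifolds of growing diameter. This gives the following consequence.

\begin{corollary}\label{co:stable}
Given $n\geq2$, $R\geq1$ and $\delta>0$, there exists $\epsilon>0$ with the following property. Let $M$ be hyperbolic, with injectivity radius everywhere between $1/R$ and $R$. Let $f:M\to N$ be $\pi_1$-injective and $(1+\epsilon)$-Lipschitz, with lift $\tilde f:\HH^n\to\Nt$. Then
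$$
|d(\tilde f(z),\tilde f(z'))-d(z,z')|\leq\delta\quad\text{whenever }d(z,z')\leq R .
$$
\end{corollary}

\begin{proof}
Consider such maps $f_j:\HH^n/\Gamma_j\to N_j$ with $\epsilon_j\to0$, and let $m^j$ be the families given by Lemma \ref{le:family}. We claim that if $z_j\to z$, the measures $\mu_j=m^j_{\tilde f_j(z_j)}$ converge weakly to $\nu_z$.

Conjugating by a convergent sequence of isometries, we may assume that $z_j=z=o$. Pass to a subsequence along which $\mu_j\to\mu$ and $\Gamma_j$ converges geometrically to a group $\Gamma$. The bounds on the injectivity radius pass to the limit, so $\HH^n/\Gamma$ is a conservative manifold.

Let $\gamma\in\Gamma\setminus\{1\}$ and $s+s'=|\gamma|$. Suppose that $\mu(C(\alpha_\gamma,s))<U(-s)$ and $\mu(C(\alpha_{\gamma^{-1}},s'))<U(-s')$. Choose $\gamma_j\in\Gamma_j$ with $\gamma_j\to\gamma$. Since the caps are closed, there is $\eta>0$ such that, for large $j$,
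$$
\mu_j(C(\alpha_{\gamma_j},s))\leq U(-s-\eta),\qquad\mu_j(C(\alpha_{\gamma_j^{-1}},|\gamma_j|-s))\leq U(-s'-\eta).
$$
By (\ref{eq:cover}) and Lemma \ref{le:two}, $(1+\epsilon_j)|\gamma_j|\geq|\gamma|+2\eta$, which is false for large $j$. Thus $\mu$ satisfies (\ref{eq:pair}), and $\mu=\sigma$. This proves the claim.

If the corollary failed, we could find such a sequence violating the conclusion at points $o$ and $z'_j$, with $z'_j\to z'\neq o$. Choose a cap $C$ centered at the direction of $z'$. As in (\ref{eq:visual}), we have $U^{-1}(\nu_{z'}(C))-U^{-1}(\nu_o(C))=d(o,z')$. The claim and Lemma \ref{le:gradient} then give $\liminf d(\tilde f_j(o),\tilde f_j(z'_j))\geq d(o,z')$. The Lipschitz bound gives the opposite inequality for the upper limit, a contradiction.
\end{proof}

\section{Shortening all the closed geodesics}

In this section $N$ is hyperbolic, and $\Nt$ is the hyperboloid $\HH^n\subset\R^{n,1}$, with origin $q_0=(1,0)$. We write $[v,v']=-\langle v,v'\rangle$. Let $\Sigma$ be the sphere at infinity of $\Nt$. We again denote its round probability measure by $\sigma$, and for $\xi\in\Sigma$ we set $\hat\xi=(1,\xi)$. The future light cone $L$ consists of the positive multiples of these vectors.

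A {\it gauge} is a continuous function $W:L\to(0,\infty)$ which is homogeneous of degree one. It defines a measure $\mu_W=W(\hat\xi)^{1-n}d\sigma(\xi)$ on $\Sigma$, whose total mass we denote by $|W|$. The Jacobian of an isometry $g$ at $\xi$ is $(g\hat\xi)_0^{1-n}$, so that
$$
g_*\mu_W=\mu_{W\circ g^{-1}} .
$$
For $q\in\HH^n$, the gauge $[q,\cdot\,]$ gives the visual measure $\nu_q$.

The {\it dual} of $W$ is the gauge
$$
W^*(v)=\max_{v'\in L}\frac{[v,v']}{2W(v')}.
$$
It is a maximum of linear forms, and it is locally Lipschitz. Duality reverses inequalities, and $W^{**}\leq W$, so $W^{***}=W^*$. The gauges $[q,\cdot\,]$ are self-dual.

We call $W$ {\it admissible} if $W^*\leq W$, that is, if $[v,v']\leq2$ whenever $W(v)\leq1$ and $W(v')\leq1$. If $W$ is admissible, so is $W^{**}$. For any gauge $V$, the gauge $\sqrt{VV^*}$ is admissible, since $[v,v']$ is bounded both by $2V(v)V^*(v')$ and by $2V(v')V^*(v)$. Self-dual gauges are closely related to the antipodal metrics of Biswas \cite{Biswas}.

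The next proposition is a limiting form of the isodiametric inequality in $\HH^n$. We use two-point symmetrization, as B\"or\"oczky and Sagmeister do for that inequality \cite{BS}.

\begin{proposition}[Isodiametric inequality on the light cone]\label{pr:iso}
Every admissible gauge satisfies $|W|\leq1$. Equality holds only if $W=[q,\cdot\,]$ for some $q\in\HH^n$.
\end{proposition}

\begin{proof}
We first show that the supremum of the masses is attained. Let $W$ be admissible. The function $q\mapsto\max_\xi[q,\hat\xi]/W(\hat\xi)$ is proper on $\HH^n$. After applying an isometry, we may assume that it attains its minimum $r$ at $q_0$. The points $\xi$ with $W(\hat\xi)=1/r$ do not lie in an open hemisphere, for otherwise moving $q_0$ towards its center would decrease the function. Hence two of them satisfy $\xi\cdot\xi'\leq0$, and admissibility gives $1\leq2/r^2$. Thus $W$ can be normalized so that $W(\hat\xi)\geq1/\sqrt2$ on $\Sigma$. In particular, the supremum is finite.

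Take a maximizing sequence of normalized gauges with $W_j=W_j^{**}$ and $|W_j|\geq1$. The measure of the set $\{\xi:W_j(\hat\xi)\leq2\}$ is then bounded below by a positive constant. Every point of $\Sigma$ is therefore at a definite distance from some point of this set, so $W_j^*$ has a uniform positive lower bound on $\Sigma$. It follows that $W_j=(W_j^*)^*$ is a maximum of uniformly bounded linear forms. By the Arzel\`a--Ascoli theorem, a subsequence converges to a maximizer.

Let $W$ be any maximizer. The admissible gauge $\sqrt{WW^*}$ is at most $W$, so it equals $W$. Thus every maximizer is self-dual, and in particular it is a maximum of linear forms.

By Rademacher's theorem, the points of $\{W=1\}$ at which $W$ is differentiable form a dense subset $Z$ of $\{W=1\}$. For $v\in Z$, the equation $dW_v=[q,\cdot\,]$ on $T_vL=v^\perp$ determines $q\in\R^{n,1}$ modulo $\R v$. By homogeneity, $[q,v]=1$. Hence exactly one solution, which we call $q_v$, satisfies $[q_v,q_v]=1$.

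Let $v,v'\in Z$ be distinct. Let $e$ be the unit spacelike vector in the direction of $v-v'$, and let $\tau$ be the reflection in $e^\perp$. It exchanges $v$ and $v'$. Let $L^\pm$ be the subsets of $L$ on which $\pm\langle\cdot,e\rangle\geq0$, and note that $v$ is interior to $L^+$. Define a gauge by
$$
W^\tau=\min(W,W\circ\tau)\ \text{ on }L^+,\qquad W^\tau=\max(W,W\circ\tau)\ \text{ on }L^- .
$$
Transporting the contribution of $L^-$ to $L^+$ by $\tau$, we see that $|W^\tau|=|W|$.

The gauge $W^\tau$ is admissible. To see this, set $K=\{W\leq1\}$ and take two points $u,u'$ of $\{W^\tau\leq1\}$. If both are in $K$, or both are in $\tau K$, then $[u,u']\leq2$. Otherwise both are in $L^+$, and we may assume that $u\in K$ and $\tau u'\in K$. In that case,
$$
[u,u']=[u,\tau u']-2\langle u,e\rangle\langle u',e\rangle\leq2 .
$$

Thus $W^\tau$ is a maximizer, and some linear form touches it from below at $v$. Near $v$, this form touches both $W$ and $W\circ\tau$ from below, so these functions have the same differential at $v$. This means that $q_v=\tau q_{v'}$, and therefore
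$$
q_v-q_{v'}=c_{vv'}(v-v')
$$
for some real number $c_{vv'}$. Three pairwise non-proportional null vectors are linearly independent. Adding the relations for three points of $Z$, we see that $c_{vv'}$ is a constant $c$. The vector $p=q_v-cv$ is then independent of $v$, and $[p,v]=1$ on $Z$. Hence $W=[p,\cdot\,]$. Since $W$ is positive, $p$ is future timelike, and since $W=W^*$, it lies on $\HH^n$. In particular, the maximal mass is $1$.
\end{proof}

We shall use the following consequence of the Cartan decomposition. Let $g_k$ be isometries with
\begin{equation}\label{eq:cartan}
g_kq_0=(\cosh D_k,\sinh D_k\,a_k),\qquad g_k^{-1}q_0=(\cosh D_k,\sinh D_k\,b_k),
\end{equation}
where $D_k\to\infty$, and where $a_k\to a$ and $b_k\to b$ in $\Sigma$. Then, for all $v\in\R^{n,1}$,
\begin{equation}\label{eq:rankone}
e^{-D_k}g_kv\longrightarrow\tfrac12[v,\hat b]\,\hat a .
\end{equation}

The next lemma combines an argument in the style of Abels, Margulis and Soifer \cite{AMS} with the extremal norm of Rota and Strang \cite{RS}.

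\begin{lemma}\label{le:gauge}
Suppose that $M$ is conservative and that $\ell_N(\rho(\gamma))\leq\ell_M(\gamma)$ for all $\gamma$. Then there is a gauge $V$ such that
\begin{equation}\label{eq:extremal}
V(\rho(\gamma)v)\leq e^{|\gamma|}\,V(v)\quad\text{for all }\gamma\in\Gamma\text{ and }v\in L .
\end{equation}
\end{lemma}

\begin{proof}
The limit set of $\Gamma$ is $S$, so $\Gamma$ contains two elements $\beta_1,\beta_2$ generating a free group of rank two. A discrete group of isometries of $\HH^n$ that fixes a point of $\Sigma$ is virtually abelian. Hence $\rho(\beta_1)$ and $\rho(\beta_2)$ have no common fixed point in $\Sigma$. Set $\beta_0=1$, and let $\ell$ denote translation length in $\HH^n$.

We claim that there is a constant $c$ such that every isometry $g$ of $\HH^n$ satisfies
$$
d(q_0,gq_0)\leq\max_{i}\ell(\rho(\beta_i)g)+c .
$$
If not, there is a sequence as in (\ref{eq:cartan}) with $D_k-\ell(\rho(\beta_i)g_k)\to\infty$ for each $i$. The trace of an isometry of translation length $\ell$ has absolute value at most $(n+1)e^\ell$. By (\ref{eq:rankone}), it follows that $[\rho(\beta_i)\hat a,\hat b]=0$, that is, $\rho(\beta_i)a=b$, for $i=0,1,2$. Then $a$ is a common fixed point, a contradiction.

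Since $\ell(\rho(\beta_i\gamma))\leq\ell_M(\beta_i\gamma)\leq|\beta_i|+|\gamma|$, we get $d(q_0,\rho(\gamma)q_0)\leq|\gamma|+c'$ for all $\gamma$. Thus the linear forms $v\mapsto e^{-|\gamma|}(\rho(\gamma)v)_0$ are uniformly bounded. Their supremum is a gauge, and it satisfies (\ref{eq:extremal}) by the triangle inequality.
\end{proof}

\begin{theorem}\label{th:geodesics}
Let $M$ be a complete conservative $n$-manifold with $\sec_M\leq-1$, and let $N$ be a complete hyperbolic $n$-manifold. Let $\rho:\pi_1(M)\to\pi_1(N)$ be an injective homomorphism with $\ell_N(\rho(\gamma))\leq\ell_M(\gamma)$ for all $\gamma$. Then $M$ is hyperbolic and, up to a change of base point in $N$, $\rho$ is induced by a Riemannian covering.
\end{theorem}

\begin{proof}
Let $V$ be given by Lemma \ref{le:gauge}. Since $|\gamma^{-1}|=|\gamma|$, the dual $V^*$ also satisfies (\ref{eq:extremal}), and so does the admissible gauge $W=\sqrt{VV^*}$. It suffices to prove that $|W|\geq1$. Indeed, Proposition \ref{pr:iso} then gives $W=[q,\cdot\,]$ for some $q\in\HH^n$. Hence
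$$
e^{d(q,\rho(\gamma)q)}=\max_{v\in L}\frac{[q,\rho(\gamma)v]}{[q,v]}\leq e^{|\gamma|},
$$
and Theorem \ref{th:loops} applies at the projection of $q$.

For a Borel set $A\subset S$, the bounded harmonic function $q\mapsto m_q(A)$ on $\HH^n$ is the Poisson integral of a unique $f_A\in L^\infty(\Sigma)$. The assignment $A\mapsto f_A$ is nonnegative and countably additive, with $f_S=1$ and $f_{\gamma A}=f_A\circ\rho(\gamma)^{-1}$. The formula
$$
m(A)=\int_\Sigma f_A\,d\mu_W
$$
therefore defines a measure on $S$ of total mass $|W|$. By Proposition \ref{pr:density}, it remains to check that $m$ satisfies (\ref{eq:pair}).

Let $(\gamma_k,s_k,s'_k)$ be a divergent sequence, and set $g_k=\rho(\gamma_k)$. Since $\rho$ is injective with discrete image, we may pass to a subsequence as in (\ref{eq:cartan}). Dividing (\ref{eq:extremal}) by $e^{D_k}$ and using (\ref{eq:rankone}), we find that
$$
V(\hat a)\,V^*(\hat b)\leq\liminf e^{|\gamma_k|-D_k}.
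$$
The sequence $g_k^{-1}$ gives the same inequality with $a$ and $b$ exchanged. Taking the geometric mean, we get $W(\hat a)W(\hat b)\leq\liminf e^{s_k+s'_k-D_k}$. We can therefore choose $t_k\leq s_k$ and $t'_k\leq s'_k$, both tending to infinity, such that
\begin{equation}\label{eq:balance}
e^{t_k+t'_k-D_k}\longrightarrow W(\hat a)W(\hat b).
\end{equation}

By (\ref{eq:cover}), we have $f_{C_k}+f_{C'_k}\circ g_k^{-1}\geq1$. Also, $m(C'_k)$ is the integral of $f_{C'_k}\circ g_k^{-1}$ against $\mu_{W\circ g_k^{-1}}$. Hence
\begin{equation}\label{eq:overlap}
e^{(n-1)t_k}m(C_k)+e^{(n-1)t'_k}m(C'_k)\geq J_k,
\end{equation}
where
$$
J_k=\int_\Sigma\max\bigl(e^{-t_k}W(\hat\xi),\,e^{-t'_k}W(g_k^{-1}\hat\xi)\bigr)^{1-n}d\sigma(\xi).
$$

We estimate $J_k$ in normal coordinates at $a_k$, writing
$$
\xi=\exp_{a_k}\bigl(2e^{-t_k}W(\hat a)\,\zeta\bigr),\qquad\zeta\in\R^{n-1}.
$$
Fix $\zeta\neq0$. Then $\xi\to a$. Since $D_k-t_k\to\infty$ by (\ref{eq:balance}), we have
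$$
(g_k^{-1}\hat\xi)_0=e^{-D_k}+\tfrac12|\xi-a_k|^2\sinh D_k\sim e^{D_k-2t_k}W(\hat a)^2|\zeta|^2 .
$$
The point $\eta=g_k^{-1}\xi$ of $\Sigma$ satisfies
$$
\tfrac12|\eta-b_k|^2\sinh D_k\leq(g_k\hat\eta)_0=1/(g_k^{-1}\hat\xi)_0=O(e^{2t_k-D_k}),
$$
so $\eta\to b$. Using (\ref{eq:balance}) again, we obtain
$$
e^{-t'_k}W(g_k^{-1}\hat\xi)=e^{-t'_k}(g_k^{-1}\hat\xi)_0\,W(\hat\eta)\sim e^{-t_k}W(\hat a)|\zeta|^2 .
$$

Let $\omega$ be the volume of the unit sphere of $\R^n$, and let $\omega'$ be the volume of the unit ball of $\R^{n-1}$. Set $\kappa=2^{n-1}\omega'/\omega$. By Fatou's lemma,
$$
\liminf J_k\geq\frac{2^{n-1}}{\omega}\int_{\R^{n-1}}\max(1,|\zeta|^2)^{1-n}\,d\zeta=2\kappa .
$$
On the other hand, the radius of $C_k$ is asymptotic to $2e^{-s_k}$, so
$$
\sigma(C_k)\sim\kappa e^{-(n-1)s_k}\leq\kappa e^{-(n-1)t_k},
$$
and likewise for $C'_k$. Thus (\ref{eq:overlap}) gives, along our subsequence,
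$$
\liminf\left(\frac{m(C_k)}{\sigma(C_k)}+\frac{m(C'_k)}{\sigma(C'_k)}\right)\geq2 .
$$
This implies (\ref{eq:pair}), and the theorem is proved.
\end{proof}

\begin{remark}
The growth condition (i) is sharp in every dimension. Take a compact hyperbolic surface with nonempty geodesic boundary. The removal of a strip, as in \cite{PT}, gives a $1$-Lipschitz homotopy equivalence from its complete extension to another hyperbolic surface, and this map shortens some closed geodesic. Let the two Fuchsian groups act on $\HH^n$, preserving a plane. The quotients have volume growth $O(e^{(n-1)R})$, and the conclusions of Theorems \ref{th:loops} and \ref{th:geodesics} both fail.
\end{remark}

\begin{remark}
For discrete faithful representations $j,\rho$ of a torsion-free group in the isometry group of $\HH^n$, Thurston's function is
$$
k(j,\rho)=\log\inf\{K>0:\ell(\rho(\gamma))\leq K\,\ell(j(\gamma))\text{ for all }\gamma\}.
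$$
It may be infinite. It may also be negative, and for geometrically finite groups Gu\'eritaud and Kassel correct it by the ratio of the critical exponents \cite[\S1.5]{GK}. Theorem \ref{th:geodesics} shows that if $j$ is conservative, then $k(j,\rho)>0$ for every $\rho$ not conjugate to $j$, whatever the critical exponents are. In contrast with Sullivan's theorem \cite{Sullivan}, no conjugacy at infinity is assumed.
\end{remark}

\begin{remark}
Corollary \ref{co:lipschitz} has the curvature hypotheses of the real Schwarz lemma of Besson, Courtois and Gallot \cite{BCG}, which compares the volumes of closed manifolds by means of a map from $N$ to $M$. The stability theorems for volume in \cite{BBCG} and for entropy in \cite{CRX} produce diffeomorphisms, under a bound on the diameter. The conclusion of Corollary \ref{co:stable} is only metric, but its constant does not depend on the diameter.
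\end{remark}

Two problems remain open to us.

\begin{question}
Does Theorem \ref{th:geodesics} remain true when $N$ has pinched negative curvature and $\Ric_N\geq-(n-1)$? Our proof uses the reflections of $\HH^n$ in Proposition \ref{pr:iso}.
\end{question}

\begin{question}
If $M$ is hyperbolic, can the bound on the Ricci curvature in the last assertion of Corollary \ref{co:lipschitz} be replaced by the lower bound $-n(n-1)$ on the scalar curvature?
\end{question}

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. A. Margulis and G. A. Soifer, Semigroups containing proximal linear maps, Israel J. Math. 91 (1995), 1--30.

\bibitem{BQ} D. Bakry and Z. Qian, Some new results on eigenvectors via dimension, diameter, and Ricci curvature, Adv. Math. 155 (2000), 98--153.

\bibitem{BBCG} L. Bessi\`eres, G. Besson, G. Courtois and S. Gallot, Differentiable rigidity under Ricci curvature lower bound, Duke Math. J. 161 (2012), 29--67.

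\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Lemme de Schwarz r\'eel et applications g\'eom\'etriques, Acta Math. 183 (1999), 145--169.

\bibitem{Biswas} K. Biswas, On Moebius and conformal maps between boundaries of CAT($-1$) spaces, Ann. Inst. Fourier 65 (2015), 1387--1422.

\bibitem{BS} K. J. B\"or\"oczky and \'A. Sagmeister, The isodiametric problem on the sphere and in the hyperbolic space, Acta Math. Hungar. 160 (2020), 13--32.

\bibitem{Bourdon} M. Bourdon, Sur le birapport au bord des CAT($-1$)-espaces, Publ. Math. IH\'ES 83 (1996), 95--104.

\bibitem{Brooks} R. Brooks, The bottom of the spectrum of a Riemannian covering, J. Reine Angew. Math. 357 (1985), 101--114.

\bibitem{CRX} L. Chen, X. Rong and S. Xu, Quantitative volume space form rigidity under lower Ricci curvature bound I, J. Differential Geom. 113 (2019), 227--272.

\bibitem{CS} M. Culler and P. B. Shalen, Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds, J. Amer. Math. Soc. 5 (1992), 231--288.

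\bibitem{Garnett} L. Garnett, Foliations, the ergodic theorem and Brownian motion, J. Funct. Anal. 51 (1983), 285--311.

\bibitem{GK} F. Gu\'eritaud and F. Kassel, Maximally stretched laminations on geometrically finite hyperbolic manifolds, Geom. Topol. 21 (2017), 693--840.

\bibitem{Hamenstadt} U. Hamenst\"adt, Entropy-rigidity of locally symmetric spaces of negative curvature, Ann. of Math. 131 (1990), 35--51.

\bibitem{Kroger} P. Kr\"oger, On the spectral gap for compact manifolds, J. Differential Geom. 36 (1992), 315--330.

\bibitem{LW} F. Ledrappier and X. Wang, An integral formula for the volume entropy with applications to rigidity, J. Differential Geom. 85 (2010), 461--477.

\bibitem{PT} A. Papadopoulos and G. Th\'eret, Shortening all the simple closed geodesics on surfaces with boundary, Proc. Amer. Math. Soc. 138 (2010), 1775--1784.

\bibitem{Parlier} H. Parlier, Lengths of geodesics on Riemann surfaces with boundary, Ann. Acad. Sci. Fenn. Math. 30 (2005), 227--236.

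\bibitem{RS} G.-C. Rota and G. Strang, A note on the joint spectral radius, Indag. Math. 22 (1960), 379--381.

\bibitem{Sullivan} D. Sullivan, On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton Univ. Press, 1981, 465--496.

\bibitem{Thurston} W. P. Thurston, Minimal stretch maps between hyperbolic surfaces, preprint, 1986, arXiv:math/9801039.

\bibitem{Yau1} S.-T. Yau, Harmonic functions on complete Riemannian manifolds, Comm. Pure Appl. Math. 28 (1975), 201--228.

\bibitem{Yau2} S.-T. Yau, On the heat kernel of a complete Riemannian manifold, J. Math. Pures Appl. 57 (1978), 191--201.

\end{thebibliography}

\end{document}
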